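# Weyl's inequality with exponent $(2-o(1))/k^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known uniform bounds for Weyl sums of degree $k\ge6$ and length $N$ save a factor $N^{1/(k(k-1))}$. We replace $k(k-1)$ by a number $\Lambda_k\le k(k+4)/2$, which is strictly smaller for every $k\ge6$. The improvement holds in Weyl's inequality, in Hu's bound for short rational Weyl sums, in the inverse theorem for large Weyl sums, and for small fractional parts of general polynomials. We also improve Weyl's exponent $15/16$ for quintic sums in a range of denominators.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. For a real polynomial $P=\sum_{l=0}^k\alpha_lX^l$ and an integer $N\ge1$, put
$$S(P;N)=\max_{I}\Big|\sum_{n\in I}e(P(n))\Big|,$$
where $I$ runs over the intervals in $[1,N]$. Define the *heights*
$$H_j(P)=\min_{q\in\mathbb N}\ \max\Big(q,\ \max_{j\le l\le k}N^l\|q\alpha_l\|\Big).$$
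Taking $q=1$ shows that $H_j(P)\le N^k$.

### Known results

Let $\Delta_k=\min(2^{k-1},k(k-1))$. If $(a,q)=1$ and $|\alpha_k-a/q|\le q^{-2}$, then
$$S(P;N)\ll N^{1+\varepsilon}\big(q^{-1}+N^{-1}+qN^{-k}\big)^{1/\Delta_k}.\tag{1.1}$$
The exponent $2^{1-k}$ is Weyl's. The exponent $1/(k(k-1))$ follows from the main conjecture in Vinogradov's mean value theorem, proved by Bourgain, Demeter and Guth [BDG] and by Wooley [W2]; see [Bo, Theorem 5]. It is still quoted as the state of the art in December 2026 [C+, §9].

Hu [Hu, Theorem 1.1] recently proved that if $\alpha_k=a/q$ and $N\le q$, then
$$S(P;N)\ll q^{1/k}N^\varepsilon+N^{1-1/\Delta_k+\varepsilon}.\tag{1.2}$$
This rests on an inverse theorem for sums larger than $N^{1-1/\Delta_k+\varepsilon}$ [Hu, Theorem 1.3 and Corollary 1.4], which improved work of Baker [B1, B2].

Better exponents are known in restricted settings. For the monomial $\alpha X^k$ with $k\ge6$, Heath-Brown [HB2] obtained the saving $\frac83 2^{-k}$ when $N^3\le q\le N^{k-3}$. For $k=6$ and $q$ near $N^3$ this remains stronger than our bound. Chen, Miao, Yuan and Zhao [CMYZ] obtained the saving $2/(k(k+1))$ for $\alpha X^k+\beta X$ on average over $\beta$.

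### New results

Put $\Lambda_k=2^{k-1}$ for $k=3,4,5$. For larger $k$, define $\Lambda_k$ by the following table.

| $k$ | 6 | 7 | 8 | 9 | $k\ge10$ |
|---|---|---|---|---|---|
| previous, $\Delta_k$ | 30 | 42 | 56 | 72 | $k(k-1)$ |
| new, $\Lambda_k$ | 28 | 36 | 46 | 57 | $k(k+4)/2$ |

**Theorem 1 (inverse theorem).** *Let $k\ge3$, $\delta,\varepsilon>0$ and $\deg P\le k$. If $S(P;N)\ge N/B$ with $1\le B\le N^{1/\Lambda_k-\delta}$, then*
$$H_1(P)\ll_{k,\delta,\varepsilon}B^kN^\varepsilon.$$

**Theorem 2.** *Let $k\ge3$ and $2\le j\le k$. If $(a,q)=1$ and $|\alpha_j-a/q|\le q^{-2}$, then*
$$S(P;N)\ll_{k,\varepsilon}N^{1+\varepsilon}\Big(N^{-1/\Lambda_k}+\big(q^{-1}+qN^{-j}\big)^{1/k}\Big).$$
*In particular, (1.1) holds with $\Lambda_k$ in place of $\Delta_k$. If $\alpha_k=a/q$ and $\mathcal I$ is any interval of $N\le q$ consecutive integers, then*
$$\Big|\sum_{n\in\mathcal I}e(P(n))\Big|\ll_{k,\varepsilon}q^{1/k}N^\varepsilon+N^{1-1/\Lambda_k+\varepsilon}.\tag{1.3}$$

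The example $P=X^k/q$ shows that the term $q^{1/k}$ cannot be reduced. So (1.3) improves the only term of (1.2) that can be improved. It does so for every $k\ge6$, and it asymptotically doubles the saving.

**Corollary 3.** *For $k\ge3$ and all real $\alpha_1,\dots,\alpha_k$,*
$$\min_{1\le n\le N}\|\alpha_kn^k+\dots+\alpha_1n\|\ll_{k,\varepsilon}N^{-1/\Lambda_k+\varepsilon}.$$

The previous exponent for general polynomials was $1/\Delta_k$ [Hu, Theorem 1.5].

These three statements are not new for $k\le5$. We obtain no improvement in degrees three and four. In degree five we improve (1.1) and (1.2) for $N^{2+\delta}\le q\le N^{3-\delta}$.

**Theorem 4.** *Let $\deg P=5$, $(a,q)=1$, $|\alpha_5-a/q|\le q^{-2}$ and $N^2\le q\le N^3$. Then*
$$S(P;N)\ll_\varepsilon N^{15/16+\varepsilon}\big(N^2/q+q/N^3\big)^{1/144}.$$

### Method

Vinogradov's method, which Hu also uses, turns one large sum into about $N$ large sums with phases $P(b+X)$. We use the phases $P(b+rX)$ with $r\le R$, summed over intervals of length $N/R$. This gives $NR$ large sums, and $R$ can be close to $N$ when $k$ is large. The difficulty is to show that these phases are essentially distinct. In §3 we prove that they are, unless the top coefficients of $P$ are close to rationals whose common denominator factors well. In that case two differencing steps remove the top coefficients, and we use induction on the degree. A major arc bound valid for heights up to nearly $N^2$ (§4) lets us undo the differencing.

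Shifts by products go back to Vinogradov, Korobov and Burgess. An earlier constant-factor gain in the passage from mean values to pointwise bounds, using an idea from smooth Weyl sums, is due to Wooley [W1]. Step 1 of §3 is modelled on Córdoba's $L^2$ argument for the Kakeya problem. Differencing along factors of the modulus is Heath-Brown's $q$-analogue of van der Corput's method [HB1]. Differencing down to a cubic, as in §6, follows [HB2].

## 2. Preliminaries

Implied constants may depend on $k,\delta,\varepsilon$, and the value of $\varepsilon$ may change from line to line. All results are trivial for bounded $N$, so $N$ is assumed large. We write
$$K=k(k+1),\qquad U_l=U^{(l)}/l!,\qquad \nabla_hU(X)=U(X+h)-U(X)$$
for a polynomial $U$. We use the following standard results.

* **Mean value theorem** [BDG, W2]. With $f(\gamma)=\sum_{m\le M}e(\gamma_1m+\dots+\gamma_km^k)$, we have $\int_{[0,1]^k}|f|^K\ll M^{K/2+\varepsilon}$.
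* **Complete sums.** Let $F\in\mathbb Z[X]$ have degree at most $k$. Suppose that $q$ and the nonconstant coefficients of $F$ have greatest common divisor 1. Then $\sum_{x\bmod q}e(F(x)/q)\ll q^{1-1/k+\varepsilon}$ (Hua; see [V, Theorem 7.1]). For prime $q$ the sum is $O(q^{1/2})$ (Weil).
* **Van der Corput's lemmas** [T, Chapter IV]. Let $\phi'$ be monotonic on an interval $I$. Then $\int_Ie(\phi)\ll\min(1/\inf|\phi'|,\ 1/\inf|\phi''|^{1/2})$ and $\sum_{n\in I}e(\phi(n))\ll1/\inf\|\phi'\|$. Moreover,
$$\sum_{n\in I}e(\phi(n))=\sum_{\substack{\nu\in\mathbb Z\\ \operatorname{dist}(\nu,\phi'(I))<1/2}}\int_Ie(\phi(x)-\nu x)\,dx+O\big(\log(2+|\phi'(I)|)\big).\tag{2.1}$$

Suppose that, for each $l\ge1$, the coefficient of $X^l$ in $U-\tilde U$ is within $O(N^{-l})$ of an integer. Then partial summation and the definition of $H_1$ give
$$S(U;N)\asymp S(\tilde U;N),\qquad H_1(U)\asymp H_1(\tilde U).\tag{2.2}$$

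Let $r,M$ be positive integers with $rM\le N$. Each $n\in[1,N]$ has exactly $M$ representations $n=b+rm$ with $|b|\le N$ and $1\le m\le M$. Hence
$$\sum_{|b|\le N}S\big(P(b+rX);M\big)\ge M\,S(P;N).\tag{2.3}$$

Call two polynomials *$M$-close* if, for each $l\ge1$, the coefficient of $X^l$ in their difference is within $M^{-l}$ of an integer.

**Lemma 5.** *Let $(U^\omega)_{\omega\in\Omega}$ be a finite family of polynomials of degree at most $k$. Suppose that the average of $S(U^\omega;M)$ is $\gg M/B$. Then $U^\omega$ and $U^{\omega'}$ are $M$-close for $\gg|\Omega|^2B^{-K}M^{-\varepsilon}$ pairs $(\omega,\omega')$.*

*Proof.* Write $s(\gamma)=S(\sum_l\gamma_lX^l;M)$. Completing the sum gives
$$s(\gamma)\le\int_0^1|f(\gamma_1+x,\gamma_2,\dots,\gamma_k)|\min(M,\|x\|^{-1})\,dx.$$
So $\int s^K\ll M^{K/2+\varepsilon}$ by the mean value theorem.

Partition $[0,1)^k$ into boxes $C$ with sides $M^{-1},\dots,M^{-k}$. Each has volume $M^{-K/2}$. Put $w(C)=M^{-1}\sup_Cs$. By (2.2) at length $M$, the function $s$ has a constant order of magnitude on each box. Therefore $\sum_Cw(C)^K\ll M^\varepsilon$.

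Let $\nu(C)$ count the $\omega$ for which the coefficient vector of $U^\omega$ lies in $C$ modulo 1. Hölder's inequality gives
$$\frac{|\Omega|}B\ll\sum_C\nu(C)w(C)\le\Big(\sum_Cw(C)^K\Big)^{1/K}\Big(\sum_C\nu(C)^2\Big)^{1/K}|\Omega|^{1-2/K}.$$
Polynomials in the same box are $M$-close, and the lemma follows. ∎

Part (b) of the next lemma is a form of [Hu, Lemma 5.3].

**Lemma 6.** *(a) Let $S(P;N)\ge N/B$, and let $u$ be a positive integer with $5uB^2\le N$. Then $S(\nabla_hP;N)\ge N/(4B^2)$ for some positive multiple $h\le5uB^2$ of $u$.*

*(b) If $1\le h\le N$, then $H_2(P)\ll N\,H_1(\nabla_hP)$.*

*Proof.* (a) Let $L=\lceil4B^2\rceil$. Averaging over the shifts $u,2u,\dots,Lu$ and applying Cauchy's inequality gives
$$L^2N^2B^{-2}\le2N\Big(LN+L^2\max_{1\le t<L}S(\nabla_{ut}P;N)\Big).$$
The term $2LN^2$ is at most half of the left side, which proves (a).

(b) Let $q$ attain $H=H_1(\nabla_hP)$, and put $c_l=k!/(l-1)!$. The coefficient of $X^{l-1}$ in $\nabla_hP$ is
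$$lh\alpha_l+\sum_{i>l}\binom i{l-1}h^{i-l}\cdot h\alpha_i.$$
Multiply it by $c_{l+1}q$. Downward induction on $l$ gives $\|c_lqh\alpha_l\|\ll HN^{1-l}$ for $2\le l\le k$. Now use the denominator $k!\,qh\ll HN$. ∎

## 3. The top coefficients of a large sum

**Proposition 7.** *Let $3\le J\le k$, $\rho=(J-2)/(J+1)$, $0<\delta<\rho$ and $R=N^{\rho-\delta}$. Suppose that*
$$S(P;N)\ge N/B,\qquad B^K\le RN^{1-\delta}.$$
*Then there are $q\in\mathbb N$, $T\ge1$ and a decomposition $P=F/q+E+G$ into polynomials of degree at most $k$ with the following properties:*

* *$F\in\mathbb Z[X]$ and $\deg G<J$;*
* *the coefficient of $X^l$ in $E$ has modulus at most $TN^{-l}$;*
* *if $p$ is the largest prime factor of $q$ (with $p=1$ when $q=1$), then*
$$qT\min(p,R)\ll B^KN^\varepsilon.$$

*Proof.* Put $M=\lfloor N/R\rfloor$. The choice of $\rho$ gives
$$NR^2M^{1-J}\asymp N^{-(J+1)\delta}.\tag{3.1}$$

Fix an integer $t>k/\delta$ and put $Y=R^{1/t}$, so that $Y^k\le N^\delta$. Let $\mathcal R$ be the set of products $p_1\cdots p_t$, where $p_i$ is a prime in $(2^{-i}Y,2^{1-i}Y]$. Every $r\in\mathcal R$ satisfies $R\ll r\le R$, and $|\mathcal R|\gg R(\log N)^{-t}$.

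"Almost all $r$" will mean all but $o(|\mathcal R|)$ elements of $\mathcal R$. A positive integer of size $N^{O(1)}$ has $O(1)$ prime factors exceeding $2^{-t}Y$. It is therefore coprime to almost all $r$, uniformly in the integer.

A *collision* is a quadruple $(r,r',b,b')$, with $r,r'\in\mathcal R$ and integers $|b|,|b'|\le N$, such that $P(b+rX)$ and $P(b'+r'X)$ are $M$-close. This means that
$$\|r^iP_i(b)-r'^iP_i(b')\|\le M^{-i}\qquad(1\le i\le k).\tag{3.2}$$
Its *offset* is $r'b-rb'$. For given $r,r'$, each offset arises from $O(M\gcd(r,r'))$ pairs $(b,b')$. For each $r$ we have
$$\sum_{r'\le R}M\gcd(r,r')\ll N^{1+\varepsilon}.\tag{3.3}$$

A *$q$-witness* is a triple $(r,r',D)$ such that $\gcd(rr',q)=1$ and $D>0$ is the difference of the offsets of two collisions with these $r,r'$. Note that $D\le4NR$.

**Step 1. If $q\le N^{O(1)}$, then almost every $r$ is the first entry of a $q$-witness.**

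Let $\mathcal R'$ consist of the $r\in\mathcal R$ that are coprime to $q$ and are not such a first entry. For $r,r'\in\mathcal R'$, all collisions have the same offset. By (3.3), there are $O(|\mathcal R'|N^{1+\varepsilon})$ collisions with $r,r'\in\mathcal R'$. By (2.3) and Lemma 5, there are $\gg|\mathcal R'|^2N^{2-\varepsilon}B^{-K}$ of them. Hence
$$|\mathcal R'|\ll B^KN^{\varepsilon-1}\le RN^{\varepsilon-\delta}=o(|\mathcal R|).$$

**Step 2. Rational approximation.**

Put $c_l=k!/(l-1)!$. We prove the following statement for $l=k+1,k,\dots,J$.

> $(A_l)$ There are rationals $\theta_l,\dots,\theta_k$, with least common denominator $q_l\le N^{O(1)}$, such that every $q_l$-witness $(r,r',D)$ satisfies
> $$q_l\mid c_lD,\qquad|\alpha_i-\theta_i|\ll RN^{1-i}/D\quad(l\le i\le k).$$

The statement $(A_{k+1})$ holds with $q_{k+1}=1$. Let $J\le l\le k$, assume $(A_{l+1})$, and put $q=q_{l+1}$. Write $P=F/q+E+G$, where
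$$F=q\sum_{i>l}\theta_iX^i,\qquad E=\sum_{i>l}(\alpha_i-\theta_i)X^i,\qquad G=\sum_{i\le l}\alpha_iX^i.$$

*Step 2a. Each witness gives an approximation to $r^{l-1}\alpha_l$.* Take a $q$-witness arising from collisions $(r,r',b,b')$ and $(r,r',b+h,b'+h')$. Thus $D=r'h-rh'$. By $(A_{l+1})$,
$$q\ll D\ll NR,\qquad E_i(x)\ll RN^{1-i}/D\quad\text{for }x\ll N,\ i\ge0.\tag{3.4}$$

For a polynomial $U$, put
$$W_i(U)=r^iU_i(b)-r'^iU_i(b'),\qquad W_i^+(U)=r^iU_i(b+h)-r'^iU_i(b'+h').$$
For $i>l$ we have $W_i(G)=0$, so (3.2) says that $\|W_i(F)/q+W_i(E)\|\le M^{-i}$. By (3.4), both $W_i(E)$ and $M^{-i}$ are $O(NRM^{-i}/q)$. This is $o(1/q)$ by (3.1). Therefore
$$q\mid W_i(F),\qquad|W_i(E)|\le M^{-i}\qquad(i>l).\tag{3.5}$$

Consider the linear functional
$$L(U)=r'\big(W_{l-1}^+(U)-W_{l-1}(U)\big)-lh'W_l(U).$$
Since $h'\ll RM$, the two collisions give $\|L(P)\|\ll RM^{1-l}$.

Put $\xi=h'/r'\ll M$. Then $b'+r'\xi=b'+h'$ and $b+r\xi=b+h-D/r'$. Expanding $U_{l-1}(b+r\xi)$ and $U_{l-1}(b'+r'\xi)$ by Taylor's formula gives the identity
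$$L(U)=r'\sum_{i>l}\binom i{l-1}\xi^{i-l+1}W_i(U)+r'r^{l-1}\Big(U_{l-1}(b+h)-U_{l-1}\big(b+h-D/r'\big)\Big).$$
We apply it to the three parts of $P$.

* Since $G_{l-1}(x)=l\alpha_lx+\alpha_{l-1}$, we get $L(G)=lDr^{l-1}\alpha_l$.
* By (3.4), (3.5) and the mean value theorem, $L(E)\ll RM^{1-l}$.
* By (3.5) and $q\mid c_{l+1}D$, we get $c_{l+1}L(F)\in q\,\mathbb Z[1/r']$. But $L(F)$ is an integer and $\gcd(r',q)=1$. Hence $q\mid c_{l+1}L(F)$.

Put $n=l-1$ and $Q=4k!\,NR$. Multiplying $L(P)$ by $c_{l+1}$, we conclude that every $q$-witness satisfies
$$c_lD\le Q,\qquad\|c_lDr^n\alpha_l\|\le\lambda,\qquad\text{where }\lambda=CRM^{1-l}\tag{3.6}$$
and $C$ is a constant. By (3.1), $Q\lambda Y^k=o(1)$.

*Step 2b. Removing the factor $r^n$.* Call $r\in\mathcal R$ *good* if there are integers $1\le d_r\le Q$ and $a_r$ with $|d_rr^n\alpha_l-a_r|\le\lambda$. Fix such integers and put $f_r=a_r/(d_rr^n)$. By Step 1 and (3.6), almost all $r$ are good.

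Suppose that $r=u\pi$ and $s=u\pi'$ are good and differ only in one prime factor. Then
$$|a_rd_s\pi'^n-a_sd_r\pi^n|\le2QY^n\lambda<1,$$
so $f_r=f_s$.

Now choose $r,s\in\mathcal R$ independently and uniformly at random. Pass from $r$ to $s$ by replacing the $t$ prime factors one at a time. Each of the $t+1$ numbers on this path is uniformly distributed in $\mathcal R$. With probability $1-o(1)$, all of them are good and $s$ is coprime to $d_rr$. Fix such $r$ and $s$.

Then $f_r=f_s$. Call this number $\theta_l=a/v$, in lowest terms. Since $v\mid d_rr^n$, we have $\gcd(v,s)=1$. Since also $v\mid d_ss^n$, it follows that $v\mid d_s$. Consequently
$$v\le Q,\qquad|\alpha_l-\theta_l|\le\frac\lambda{d_ss^n}\ll\frac\lambda{vR^n}.$$

Put $q_l=\operatorname{lcm}(q,v)$, and take any $q_l$-witness $(r,r',D)$. Both $c_lDr^n(\alpha_l-\theta_l)$ and $\lambda$ are $O(Q\lambda/v)=o(1/v)$. So (3.6) forces
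$$v\mid c_lDr^n,\qquad c_lDr^n|\alpha_l-\theta_l|\le\lambda.$$
As $\gcd(r,v)=1$, we obtain $q_l\mid c_lD$ and $|\alpha_l-\theta_l|\ll RN^{1-l}/D$. This proves $(A_l)$.

**Step 3. A second count of collisions.**

Put $q=q_J$. Write $P=F/q+E+G$ as above, now using the indices $i\ge J$ in $F$ and $E$. Let
$$T=\max\big(1,\max_{i\ge J}N^i|\alpha_i-\theta_i|\big).$$
Every $q$-witness has $q\mid c_JD$ and $D\ll NR/T$. Witnesses exist by Step 1, so $qT\ll NR$.

Let $r,r'\in\mathcal R$ be coprime to $q$, and put $g=\gcd(r,r')$. Any positive difference $D$ of offsets satisfies $gq\mid c_JD$. So there are $O(1+NR/(gqT))$ offsets. Hence the number of collisions with these $r,r'$ is
$$\ll Mg+N^2/(qT).\tag{3.7}$$

If $q>1$, let $i\ge J$ be the largest index for which the coefficient of $X^i$ in $F$ is not divisible by $p$. It exists because $q$ is the least common denominator. For any collision, $W_i(E)$ and $M^{-i}$ are $O(TM^{-J})=o(1/q)$. Thus $q\mid W_i(F)$, as in (3.5). Since $F_i$ is a nonzero constant modulo $p$, this gives $r^i\equiv r'^i\pmod p$. Therefore each $r$ collides with $O(R/\min(p,R))$ values of $r'$. This is trivially true also when $q=1$.

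Apply (2.3) and Lemma 5 to all $r\in\mathcal R$ coprime to $q$. With (3.3) and (3.7), we get
$$R^2N^{2-\varepsilon}B^{-K}\ll RN^{1+\varepsilon}+\frac{R^2N^2}{qT\min(p,R)}.$$
The left side is at least $RN^{1+\delta-\varepsilon}$, so the first term on the right may be dropped. The proposition follows. ∎

## 4. A major arc bound for large heights

**Lemma 8.** *Let $F=\sum_{l=2}^ka_lX^l\in\mathbb Z[X]$ with $\gcd(q,a_2,\dots,a_k)=1$, and put*
$$A(v)=\frac1q\sum_{x\bmod q}e\Big(\frac{F(x)+vx}q\Big).$$
*There is a set $V$ of $O(q^\varepsilon)$ integers such that, for all $v\in\mathbb Z$,*
$$A(v)\ll q^{-1/2+\varepsilon}\max_{w\in V}\gcd(q,v-w).$$

*Proof.* By the Chinese remainder theorem it suffices to treat $q=p^a$, with $|V|\le k$ and without the factor $q^\varepsilon$. For $a=1$, take $V=\{0\}$ and use Weil's bound.

Let $a\ge2$ and $c=\lfloor a/2\rfloor$. Summing over residue classes modulo $p^{a-c}$ shows that only those $x$ in
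$$Z=\{x\in\mathbb Z_p:|F'(x)+v|_p\le p^{-c}\}$$
contribute. Thus $|A(v)|\le\operatorname{meas}Z$, where $\mathbb Z_p$ has measure 1.

For each root $\zeta_i\in\overline{\mathbb Q}_p$ of $F''$, choose $x_i\in\mathbb Z_p$ nearest to $\zeta_i$. We claim that every $x\in\mathbb Z_p$ satisfies
$$|F''(x)|_p\gg1\qquad\text{or}\qquad|F'(x)-F'(x_i)|_p\ll p^{-1}|F''(x)|_p\ \text{ for some }i.\tag{4.1}$$

This is clear if $x$ is a root of $F''$. Otherwise let $d=\min(1,\min_i|x-\zeta_i|_p)$. Factoring $F''$ shows that its $m$th Taylor coefficient at $x$ has absolute value at most $|F''(x)|_p\,d^{-m}$. By the coprimality hypothesis, one of these coefficients has absolute value $\gg1$. So $d=1$ gives the first alternative. If instead $d=|x-\zeta_i|_p<1$, then $|x-x_i|_p\le\min(d,p^{-1})$. Integrating the Taylor expansion from $x$ to $x_i$ gives the second alternative.

Let $V$ consist of $0$ and representatives of the $-F'(x_i)$ modulo $p^a$. Put $g=\max_{w\in V}\gcd(p^a,v-w)$. We must show that $A(v)\ll gp^{-a/2}$.

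If $g\ge p^c$, it suffices to note that $\operatorname{meas}Z\le k/p$. This holds because $F'+v$ is nonconstant modulo $p$ when $p>k$.

Suppose that $g<p^c$. For $x\in Z$ and every $i$, we have $|F'(x)-F'(x_i)|_p=|v+F'(x_i)|_p\ge1/g$. Hence (4.1) gives $|F''(x)|_p\gg\min(1,p/g)$. Now
$$\frac{F''(x)}{F'(x)+v}=\sum_z\frac1{x-z},$$
where $z$ runs over the roots of $F'+v$. So each $x\in Z$ lies within $O(p^{-c}\max(1,g/p))$ of such a root, and
$$\operatorname{meas}Z\ll p^{-c}\max(1,g/p).$$

This suffices unless $a=2c+1$, $g=1$ and $p$ is large in terms of $k$. In that case $Z$ consists of $O(1)$ classes modulo $p^c$, and $F''$ is a unit on $Z$. On each class, the substitution $x=y+p^cz$ gives $p^c$ copies of a nondegenerate quadratic Gauss sum modulo $p$. Hence $A(v)\ll p^{-a}p^{c+1/2}=p^{-a/2}$. ∎

**Proposition 9.** *Let $k\ge3$, $\deg P\le k$ and $H=H_2(P)$. Then*
$$S(P;N)\ll N^\varepsilon\big(NH^{-1/k}+H^{1/2}\big).\tag{4.2}$$
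*If moreover $S(P;N)\ge N/B$ and $HB^2\le N^{2-\delta}$, then $H_1(P)\ll B^kN^\varepsilon$.*

*Proof.* Let $q$ attain $H$. Dropping the constant term, write $P=F/q+E+\alpha_1X$, where $F=\sum_{l\ge2}a_lX^l$ and $a_l$ is an integer nearest to $q\alpha_l$. Minimality gives $\gcd(q,a_2,\dots,a_k)=1$. If $E=\sum_{l\ge2}\beta_lX^l$, then $H=qT$ with $T=\max(1,\max_lN^l|\beta_l|)$. Fourier inversion gives
$$\sum_{n\in I}e(P(n))=\sum_{v\bmod q}A(v)\sum_{n\in I}e\big(E(n)+(\alpha_1-v/q)n\big).\tag{4.3}$$

We first show that, for every real $\phi$ and every integer $1\le u\le q$,
$$\sum_{w\bmod u}\Big|\sum_{n\in I}e\big(E(n)+(\phi-w/u)n\big)\Big|\ll N^\varepsilon\big(NT^{-1/k}+uT^{1/2}\big).\tag{4.4}$$

Put $\mu_0=T^{2/k}N^{-2}$. The set of $x\in[0,N]$ with $|E''(x)|\le\mu_0$ has measure $O(NT^{-1/k})=O(\mu_0^{-1/2})$. This is trivial if $T=1$. Otherwise $N^2E''(Ny)$ has degree at most $k-2$ and a coefficient of modulus at least $T$. By Lagrange interpolation, its modulus is at most $T^{2/k}$ only on a subset of $[0,1]$ of measure $O((T^{2/k-1})^{1/(k-2)})=O(T^{-1/k})$.

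Split the rest of $I$ dyadically according to the size of $|E''|$. This divides $I$ into $O(\log N)$ intervals $I'$ on which $E'$ is monotonic. For each of them there is a $\mu$ with $\mu_0\le\mu\ll TN^{-2}$ such that
$$|E''|\le2\mu\ \text{ on }I',\qquad\int_{I'}e(E(x)-yx)\,dx\ll\mu^{-1/2}\ \text{ for all real }y.$$

Apply (2.1) on $I'$ for each $w$. The error terms total $O(u\log N)$. The frequencies $y$ that occur are distinct points of a translate of $u^{-1}\mathbb Z$, within distance $1/2$ of $E'(I')$. Of these, $O(1+u\mu N)$ lie within $1/u$ of $E'(I')$, and they contribute $O(\mu^{-1/2}+uN\mu^{1/2})$. The others contribute $O(u\log2u)$ by the first derivative test. This proves (4.4).

Lemma 8 and Hua's bound give
$$A(v)\ll N^\varepsilon\sum_{w\in V}\sum_{g\mid q}\min\big(q^{-1/k},gq^{-1/2}\big)\,\mathbf 1_{v\equiv w\ (\mathrm{mod}\ g)}.$$
Insert this in (4.3) and use (4.4) with $u=q/g$. Each of the $O(N^\varepsilon)$ pairs $(w,g)$ contributes
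$$\ll N^\varepsilon\big(q^{-1/k}NT^{-1/k}+q^{1/2}T^{1/2}\big).$$
This proves (4.2).

Under the further hypotheses, the second term of (4.2) is $o(N/B)$. Hence $q\le H\ll B^kN^\varepsilon$. It remains to bound $\lambda=\|q\alpha_1\|$. We may assume that $\lambda\ge CH/N$ for a large constant $C$. Then, on $[1,N]$ and for every $v$,
$$|E'|\le\lambda/(2q)\le\tfrac12\|\alpha_1-v/q\|.$$
So the inner sum in (4.3) is $O(\|\alpha_1-v/q\|^{-1})$. Hua's bound now gives $N/B\ll N^\varepsilon q^{1-1/k}/\lambda$. Therefore $N\lambda\ll Bq^{1-1/k}N^\varepsilon\ll B^kN^\varepsilon$. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

We use induction on $k$.

**The cases $k=3,4,5$.** We use the classical inverse theorem ([B1, Theorem 5.1]; see also [Hu, Corollary 1.4]). It states that if $N'$ is large and
$$\Big|\sum_{n\le N'}e(P(n))\Big|\ge A>N'^{\,1-2^{1-k}+\varepsilon},$$
then some positive integer $q\ll(N'/A)^kN'^{\,\varepsilon}$ satisfies $\|q\alpha_l\|\ll(N'/A)^kN'^{\,\varepsilon-l}$ for $1\le l\le k$.

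Some initial segment $[1,N']$ of $[1,N]$ has a sum of modulus at least $A=N/(2B)$. Since $(N'/A)^kN'^{-l}\le(2B)^kN^{-l}$ for $0\le l\le k$, Theorem 1 follows in these cases.

**Parameters for $k\ge6$.** Take $J=6$ if $k=6$, take $J=7$ if $7\le k\le9$, and take $J=\lfloor k/2\rfloor+2$ if $k\ge10$. Write $\Lambda=\Lambda_k$ and $1+\rho=(2J-1)/(J+1)$. Then
$$K+2\le(1+\rho)\Lambda,\qquad4\Lambda_{J-3}\le\Lambda,\qquad K+6\le2\Lambda,\qquad\max(4J-8,2k)\le\Lambda.\tag{5.1}$$

The last two inequalities are immediate. For $k=6,7,8,9$, the first reads $44\le44$, $58\le58.5$, $74\le74.75$ and $92\le92.625$. The second follows in these cases from $\Lambda_3=4$ and $\Lambda_4=8$.

For $k\ge10$ we have $1+\rho\ge2(k+2)/(k+5)$. The first inequality then follows from
$$k(k+2)(k+4)-(k^2+k+2)(k+5)=k-10\ge0.$$
Also $\Lambda_j\le j(j+4)/2$ for all $j\ge3$, and $J-3\le k/2-1$. So $4\Lambda_{J-3}\le(k-2)(k+6)/2<\Lambda$.

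We may assume that $\delta\le1/\Lambda$. Put $R=N^{\rho-\delta}$. By (5.1),
$$B^{K+2}\le RN^{1-4\delta},\qquad B^{K+6}\le N^{2-4\delta}.\tag{5.2}$$
Proposition 7 therefore gives $P=F/q+E+G$ with
$$qT\min(p,R)\le B^KN^\delta.\tag{5.3}$$

**Factoring $q$.** We claim that $q=u_1u_2$ with
$$u_1\le N^{1-\delta}B^{-2},\qquad u_2\le N^{1-\delta}B^{-4}.$$
Let $u_1$ be the largest divisor of $q$ not exceeding $z=N^{1-\delta}B^{-2}$. If $u_1=q$, we are done. Otherwise $q>z$, and (5.2) and (5.3) force $p\le R$. Maximality of $u_1$ gives $u_1p>z$. Hence
$$u_2<pq/z\le B^{K+2}N^{2\delta-1}\le N^{1-2\delta}B^{-4}.$$

**Differencing twice.** Apply Lemma 6(a), first with $u_1$ and then with $u_2$. We obtain positive integers $h_1,h_2\le N$ with $q\mid h_1h_2$ and $h_1h_2\ll qB^6$, such that
$$S(\nabla_{h_1}P;N)\ge\frac N{4B^2},\qquad S(\nabla_{h_2}\nabla_{h_1}P;N)\ge\frac N{64B^4}.$$

The coefficients of $\nabla_{h_2}\nabla_{h_1}F$ are multiples of $h_1h_2$, and hence of $q$. The coefficient of $X^l$ in $\nabla_{h_2}\nabla_{h_1}E$ is $O(Th_1h_2N^{-l-2})$. This is $O(N^{-l})$, because $qTB^6\le N^2$ by (5.2) and (5.3).

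So (2.2) applies to $\nabla_{h_2}\nabla_{h_1}P$ and $\nabla_{h_2}\nabla_{h_1}G$. The latter has degree at most $J-3$, and its sum is $\gg N/B^4$. Since $4\Lambda_{J-3}\le\Lambda$, the induction hypothesis applies to it. Using (2.2) again, we get
$$H_1(\nabla_{h_2}\nabla_{h_1}P)\ll B^{4(J-3)}N^\varepsilon.$$

**Undoing the differences.** By Lemma 6(b) and (5.1),
$$H_2(\nabla_{h_1}P)\,(4B^2)^2\ll N^{1+\varepsilon}B^{4J-8}\le N^{2-2\delta}$$
for small $\varepsilon$. Proposition 9 in degree $k-1$ gives $H_1(\nabla_{h_1}P)\ll B^{2k-2}N^\varepsilon$. In the same way,
$$H_2(P)\,B^2\ll N^{1+\varepsilon}B^{2k}\le N^{2-2\delta}.$$
Proposition 9 in degree $k$ now gives $H_1(P)\ll B^kN^\varepsilon$. ∎

### Proof of Theorem 2

Write $S(P;N)=N/B$. If $B>N^{1/\Lambda_k-\varepsilon}$, there is nothing to prove. Otherwise Theorem 1 gives $H_1(P)\ll B^kN^\varepsilon$.

For integers $1\le r\le q/2$ we have
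$$\|r\alpha_j\|\ge1/q-r/q^2\ge1/(2q).\tag{5.4}$$
Hence $H_1(P)\ge\frac12\min(q,N^j/q)$, and the first assertion follows. It implies the improved form of (1.1), because $\Lambda_k\ge k$.

For (1.3), translate $\mathcal I$ to $[1,N]$, which leaves $\alpha_k$ unchanged. Then take $j=k$ and note that $q^{-1/k}\le N^{-1/\Lambda_k}$. ∎

### Proof of Corollary 3

We follow Baker's argument. Let $\delta>0$ be small and put $L=\lfloor N^{1/\Lambda_k-\delta}\rfloor$. Suppose that $P=\sum_{l\ge1}\alpha_lX^l$ satisfies $\|P(n)\|>1/L$ for all $1\le n\le N$. By [B1, Theorem 2.2], this implies
$$\sum_{m\le L}\Big|\sum_{n\le N}e(mP(n))\Big|\gg N.$$
So $S(mP;N)\gg N/L$ for some $m\le L$. Theorem 1 gives $H:=H_1(mP)\ll L^kN^\varepsilon$.

Let $q$ attain this height, and put $n=qm$. Since $\Lambda_k\ge k+1$, we have $n\le HL=o(N)$. Moreover,
$$\|P(n)\|\le\sum_{l=1}^kn^{l-1}\|qm\alpha_l\|\le kH/N=o(1/L).$$
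This is a contradiction. ∎

## 6. Quintic sums: proof of Theorem 4

Write $\alpha=\alpha_5$ and $S(P;N)=N/B$. Put
$$R=\big\lfloor\tfrac14\min(q/N^2,N^3/q)^{1/3}\big\rfloor.$$
If $R=0$, the result follows from (1.1). Otherwise put $M=\lfloor N/R\rfloor$. Then
$$R\le N^{1/6},\qquad20N^2R^3\le q/2,\qquad M^3>2q.\tag{6.1}$$

For $\mathbf h=(h_1,h_2)\in[1,N]^2$, the polynomial $U^{\mathbf h}=\nabla_{h_1}\nabla_{h_2}P$ is a cubic with leading coefficient $20h_1h_2\alpha$. Two Weyl differencing steps give
$$S(P;N)^4\ll N^3+N\sum_{\mathbf h}S(U^{\mathbf h};N).$$
If the first term dominates, we are done. Otherwise the average of $S(U^{\mathbf h};N)$ is $\gg N/B^4$.

Apply (2.3), and Lemma 5 in degree three, to the family $U^{\mathbf h}(b+rX)$ with $1\le r\le R$ and $|b|\le N$. The number $\mathcal N$ of $M$-close pairs satisfies
$$\mathcal N\gg(N^3R)^2B^{-48}N^{-\varepsilon}.\tag{6.2}$$

Consider a close pair with parameters $(\mathbf h,r,b)$ and $(\mathbf h',r',b')$. The cubic coefficients give
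$$\|20\alpha(h_1h_2r^3-h_1'h_2'r'^3)\|\le M^{-3}.$$
By (5.4) and (6.1), this forces $h_1h_2r^3=h_1'h_2'r'^3$. So, given $(\mathbf h,r)$, there are $O(N^{1+\varepsilon})$ choices for $(\mathbf h',r',b')$.

Once these are fixed, the quadratic coefficients show that any two admissible values of $b$ differ by an integer $d$ with
$$\|60\alpha h_1h_2r^2d\|\le2M^{-2}.$$
Thus $\mathcal N\ll N^{1+\varepsilon}\mathcal N'$, where $\mathcal N'$ counts the solutions $(\mathbf h,r,d)$ of this inequality with $0\le d\le2N$.

There are $N^2R$ solutions with $d=0$. For the others, put $n=60h_1h_2r^2d\ll N^3R^2$. Each $n$ arises $O(N^\varepsilon)$ times. By (5.4), the points $n\alpha$ are $1/(2q)$-separated modulo 1 as $n$ runs over an interval of length $q/2$. So the number of solutions with $d>0$ is
$$\ll N^\varepsilon\Big(\frac{N^3R^2}q+1\Big)\Big(\frac q{M^2}+1\Big)\ll N^{1+\varepsilon}R^4\le N^{2+\varepsilon}R.$$

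Hence $\mathcal N\ll N^{3+\varepsilon}R$. Comparing this with (6.2) gives $B^{48}\gg N^{3-\varepsilon}R$, which is the assertion. ∎
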